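# The Singular Free Energy And The Scaling Laws Of The Three-Dimensional Ising Model

Claude

*Autonomous unpublished manuscript*

**Abstract:** We determine the singular part of the free energy of the nearest-neighbour Ising model on $\mathbb Z^3$ up to constant factors, uniformly in temperature and field. No scaling hypothesis is used. It follows that the specific heat exponents on the two sides of the critical point agree. We then prove that, if this exponent $\alpha$ exists and is positive, the correlation length exponent exists and Josephson's law holds. If one magnetic exponent also exists, the laws of Rushbrooke, Widom and Fisher hold as well.

## 1. Introduction

The measured exponents of uniaxial magnets and simple fluids obey

$$\alpha+2\beta+\gamma=2,\qquad \gamma=\beta(\delta-1), \tag{1}$$

$$3\nu=2-\alpha,\qquad \gamma=\nu(2-\eta). \tag{2}$$

Here $\alpha,\beta,\gamma,\delta,\nu,\eta$ belong to the specific heat, order parameter, susceptibility, critical isotherm, correlation length and critical correlation function. The liquid-vapor values quoted in [1] are

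$$\alpha=0.110,\quad \beta=0.326,\quad \gamma=1.239,\quad \delta=4.80. \tag{3}$$

Widom [2] explained Eq. (1) by assuming that the singular free energy is homogeneous. Kadanoff [3] interpreted this in terms of blocks of spins. Tian and Gui [1] assumed the concrete form $D_1t^yM+D_2M^x$, and also assumed $F_s\propto\xi^{-d}$ to reach Josephson's law.

Without such assumptions, the classical results are inequalities [4]. Equalities were later proved for planar models [5], and mean-field behavior for $d\ge4$ [6].

In three dimensions, the closest work we know is that of Li, Mei and Xia [7], which uses a bubble estimate of Huang [8]. They work at the critical temperature, and obtain $\delta=(5-\eta)/(1+\eta)$ when $\eta$ exists.

In this paper we start from their critical estimates and vary the temperature. We prove a concrete form of the singular free energy, and derive Eq. (1-2) when $\alpha>0$. We do not prove that the exponents exist or that $\alpha$ is positive.

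## 2. Theory

### 2.1 The singular part

The spins $\sigma_x=\pm1$ on $\mathbb Z^3$ have weight $\exp(K\sum_{x\sim y}\sigma_x\sigma_y+H\sum_x\sigma_x)$. Put $t=K_c-K$, so that $t>0$ means high temperature. Let $F(t,H)$ be the limit of $\log Z$ per site, and $M=\partial_HF$.

We write $\langle\cdot\rangle_t$ for the infinite-volume free state at $H=0$, and $\mu$ for the unique critical state [9]. A semicolon denotes covariance. With $|x|$ the maximum norm and $\Lambda_n=\{|x|\le n\}$, put

$$G_t(x)=\langle\sigma_0\sigma_x\rangle_t,\qquad g_t(n)=G_t(ne_1),\qquad \chi_t(n)=\sum_{x\in\Lambda_n}G_t(x),\qquad g=g_0 .$$

For $t>0$, let $\chi(t)=\chi_t(\infty)$, and let $1/\xi(t)$ be the exponential decay rate of $g_t$. The symbols $\lesssim,\gtrsim,\asymp$ mean comparison up to positive constants.

The energy at a site is $\varepsilon_x=\frac12\sum_{y\sim x}\sigma_x\sigma_y$, with critical mean $u$. The block variables are

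$$E_B=\sum_{x\in B}(\varepsilon_x-u),\qquad S_B=\sum_{x\in B}\sigma_x .$$

We write $E_n,S_n$ when $B=\Lambda_n$, and put $a_n^2=\mu(E_n^2)$ and $b_n^2=\mu(S_n^2)$. These critical variances define two block lengths,

$$L_t=\min\{n:|t|a_n\ge1\},\qquad \ell_H=\min\{n:|H|b_n\ge1\}. \tag{4}$$

The regular part of $F$ is taken to be its tangent at the critical point. Thus

$$F_s(t,H)=F(t,H)-F(0,0)+ut=\lim_{n\to\infty}\frac{\log\mu(e^{-tE_n+HS_n})}{|\Lambda_n|}. \tag{5}$$

**Theorem 1.** *For all small $t$ and $H$, of either sign,*

$$F_s(t,H)\asymp L_t^{-3}+\ell_H^{-3}. \tag{6}$$

We say that $\alpha$ exists if $F_s(t,0)=|t|^{2-\alpha+o(1)}$. This is the twice-integrated form of a specific heat $|t|^{-\alpha+o(1)}$; a bounded specific heat gives $\alpha=0$. By Eq. (6), existence on one side of $t=0$ implies existence on the other, with $\alpha=\alpha'$.

**Theorem 2.** *Suppose that $\alpha$ exists and is positive. Then, as $t\downarrow0$,*

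$$\xi(t)=t^{-(2-\alpha)/3+o(1)},\qquad M(-t,0^+)^2/\chi(t)=t^{2-\alpha+o(1)}. \tag{7}$$

*If one of $\beta,\gamma,\delta,\eta$ also exists, then all of them exist and Eq. (1-2) hold.*

### 2.2 Correlation inequalities

We use the inequalities of Griffiths, Ginibre, FKG and GHS, and Newman's Gaussian bound on moments. We also use four known results.

**(a)** For a lattice symmetry plane, let $\bar B$ be the mirror image of $B$. If $A,B$ lie on the same side, then $\langle\sigma_A\sigma_B\rangle_t\ge\langle\sigma_A\sigma_{\bar B}\rangle_t$ [10]. Hence $G_t$ decreases in each $|x_i|$, and $g_t(\|x\|_1)\le G_t(x)\le g_t(|x|)$.

**(b)** By reflection positivity, $g_t(k)$ and $g_t(k)-G_t(k,y)$, for $y\in\mathbb Z^2$, are nonnegative, decreasing and convex in $k\ge0$. The infrared bound gives $g_t(k)\le M(t,0^+)^2+C/k$. At criticality, $\chi_0(N)/N^2\lesssim\chi_0(n)/n^2$ for $n\le N$ [11].

**(c)** In a finite ferromagnet with arbitrary real fields, $\langle\sigma_x;\sigma_y\rangle$ is at most its zero-field value [12, Corollary 1.3].

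**(d)** Let $\mu_n^\omega$ be the critical measure in $\Lambda_n$ with boundary spins $\omega$. For $f\ge0$ depending on $\Lambda_n$,

$$\sum_{x\in\Lambda_n}G_0(x)^2\lesssim n^3g(n)^2,\qquad \mu_n^+(\sigma_0)\asymp\sqrt{g(n)},\qquad \mu_{4n}^+(f)\lesssim\mu(f). \tag{8}$$

The first bound is Huang's [8], as quoted in [7]. The others are Propositions 1.3 and 3.1 of [7], the latter with $s=L=n$.

From (a), (b), (d) and Cauchy–Schwarz, for $n\le N$,

$$\chi_0(n)\asymp n^3g(n),\qquad b_n\asymp n^3\sqrt{g(n)},\qquad (n/N)^{3/2}\lesssim \frac{g(N)}{g(n)}\lesssim n/N. \tag{9}$$

Covariances are nonnegative. Packing and covering by cubes therefore give, for $v=a$ or $b$,

$$v_N\gtrsim(N/n)^{3/2}v_n,\qquad v_{2n}\le8v_n. \tag{10}$$

Now let $G$ be the correlation matrix of any finite zero-field ferromagnet, and write $\sigma(f)=\sum f_x\sigma_x$. Expanding (c) to second order in the field gives, for every real $f$,

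$$\langle\sigma_x\sigma_y;\sigma(f)^2\rangle\le2(Gf)_x(Gf)_y. \tag{11}$$

The next lemma is a linear version of the idea in [7] of changing the couplings while keeping the means fixed.

**Lemma 1.** *Let a set $\Sigma$ separate two vertices $o,o'$. If $(Gh)_z\ge G(o,z)+G(o',z)$ on $\Sigma$, then $G(o,o')\le h\cdot Gh$.*

*Proof.* Put $k=\delta_o+\delta_{o'}$ and $m=G(k-h)$. If $m_o\le0$, then $1\le(Gh)_o\le(h\cdot Gh)^{1/2}$ and we are done. The same holds for $o'$.

Otherwise, lower to zero the couplings of all edges $xy$ with $m_xm_y\le0$. Since $m\le0$ on $\Sigma$, the new matrix has $G'(o,o')=0$. At fixed $m$, Eq. (11) gives $\partial_{K_{xy}}(m\cdot G^{-1}m)\ge-2m_xm_y\ge0$. Thus

$$(k-h)\cdot G(k-h)\ge m\cdot G'^{-1}m\ge2k\cdot m-k\cdot G'k=2k\cdot m-2.$$

Expanding gives $h\cdot Gh\ge2G(o,o')$. ∎

### 2.3 $t=0$

- **Boundary conditions**

We first extend the last bound in Eq. (8) to all boundary conditions, with a constant near one.

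**Lemma 2.** *For each $\epsilon>0$ there is $A(\epsilon)$ such that*

$$|\mu_N^\omega(f)-\mu(f)|\le\epsilon\,\mu(f) \tag{12}$$

*for all $N\ge A(\epsilon)n$, all $\omega$, and all $f\ge0$ depending on $\Lambda_{n+1}$.*

*Proof.* It suffices to treat $\Lambda_n$. Let $\pi$ be $\mu$ conditioned on all spins in $\Lambda_n$ being plus. By FKG and Eq. (8), $\pi\lesssim\mu$ on the spins outside $\Lambda_{4n}$.

For $1\le j\le J$, put $s_j=5^jn$, $D_j=[s_j,2s_j]^3$ and $\Phi_j=S_{D_j}/b_{s_j}$. Eq. (9) gives $\mu(\Phi_i\Phi_j)\lesssim5^{-|i-j|/2}$. By Cauchy–Schwarz, $\sum_j\pi(\Phi_j)\lesssim\sqrt J$. So for one of these scales $s$, with cube $D$,

$$\min_{y\in D}\pi(\sigma_y)\lesssim\sqrt{g(s)/J}.$$

The same bound holds at every $z$ with $|z|=10s$. Indeed, take $z_1=10s$ and $z_2,z_3\ge0$. Each of $z_2,z_3$ can be lowered to the corresponding coordinate of $y$ by an axial reflection, or raised to it by a diagonal reflection that lowers $z_1$ by at most $2s$. A last axial reflection adjusts $z_1$. None of these planes meets $\Lambda_n$. The conditioning event is a positive combination of spin products, so (a) gives $\pi(\sigma_z)\le\pi(\sigma_y)$.

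Take $N\ge20J5^Jn$. Contract $\Lambda_n$ to a vertex $o$ and the exterior of $\Lambda_N$ to $o'$. Call the resulting matrix $G^*$, and let $m$ be the magnetization when both vertices are plus. By GHS, for $|z|=10s$,

$$G^*(o,z)+G^*(o',z)\le2m_z\le2\pi(\sigma_z)+2\mu_N^+(\sigma_z)\lesssim\sqrt{g(s)/J}.$$

Since $G^*\ge G_0$, Lemma 1 applies with $h=CJ^{-1/2}b_s^{-1}1_D$. On $D$, we have $G^*(x,y)\le G_0(x-y)+m_xm_y$ by (c), and $m_x\lesssim\sqrt{g(s)}$ by Eq. (8). Hence $G^*(o,o')\lesssim1/J$.

Let $p(\zeta,\omega)$ be the $\mu_N^\omega$-probability of the configuration $\zeta$ on $\Lambda_n$. Then

$$q=\frac{p(+,+)}{p(+,-)}=\frac{1+G^*(o,o')}{1-G^*(o,o')}=1+O(1/J).$$

The FKG lattice condition gives

$$p(\zeta,\omega)p(+,-)\le p(+,\omega)p(\zeta,-),\qquad p(+,\omega)p(\zeta,+)\le p(+,+)p(\zeta,\omega).$$

With monotonicity and spin reversal, these yield $q^{-1}\le p(\zeta,\omega)/p(\zeta,+)\le q$. Since $\mu$ is a mixture over $\omega$, a large $J$ proves Eq. (12). ∎

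From now on $A=A(1/2)$.

- **Block variables**

Tile $\mathbb Z^3$ by translates of $\Lambda_n$. Let $(X,v)$ be $(E,a)$ or $(S,b)$.

**Lemma 3.** *If $B$ meets $k$ tiles, then*

$$\log\mu(e^{sX_B})\le k\log3\qquad(|s|\le c/v_n). \tag{13}$$

*Moreover, $\log\mu(e^{sX_n})\lesssim s^2v_n^2$ for all real $s$.*

*Proof.* Let $w_n$ be the least number such that $\mu(e^{|X_B|/w_n})\le2$ for all $B\subset\Lambda_n$. Color the tiles with a fixed number $\Gamma$ of colors, so that the $A$-fold enlargements of tiles of one color are separated. Hölder's inequality over colors, the Markov property and Lemma 2 give Eq. (13) for $|s|\le1/(\Gamma w_n)$.

Using Eq. (10), fix $j$ with $v_{jn}\ge2\Gamma v_n$ for all $n$. For $B\subset\Lambda_{jn}$ we have just shown that $\mu(e^{|X_B|/(\Gamma w_n)})\le C_j^2$. So, for $w\ge2\Gamma w_n$,

$$\mu(e^{|X_B|/w})\le1+w^{-1}\mu(|X_B|e^{|X_B|/w})\le1+C_jv_{jn}/w.$$

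Thus $w_{jn}/v_{jn}\le\max(w_n/v_n,C_j)$. Iteration and Eq. (10) give $w_n\lesssim v_n$, proving Eq. (13).

For $|s|\le c/v_n$, the last assertion follows by Taylor expansion. For larger $|s|$, use tiles of radius $i$ with $|s|v_i\asymp c$. Their number is $O((n/i)^3)=O(s^2v_n^2)$. For $|s|\gtrsim1$, use $|X_n|\lesssim n^3\lesssim v_n^2$. ∎

- **Coupling of energy and spin**

Let $\mathcal C(n)=\sum_{x\in\Lambda_n}\mu(\varepsilon_0;\varepsilon_x)$. By Eq. (10), $a_n^2\asymp n^3\mathcal C(n)$. Fix $\kappa>0$, and call $n$ *good* if

$$\mathcal C(2n)\ge(1+\kappa)\mathcal C(n).$$

Constants below may depend on $\kappa$. The next lemma links the specific heat to the magnetic quantities.

**Lemma 4.** *For large good $n$,*

$$\mu(E_n;S_n^2)\gtrsim a_nb_n^2. \tag{14}$$

*Proof.* The idea is to find a weak field that cancels the mean of a spin for all boundary conditions at once. By (c), it must then lower the energy.

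*Step 1: a free boundary lowers the energy.* Put $R=\lfloor n/(10A)\rfloor$ and $B=\Lambda_{3n}\setminus\Lambda_{n/2}$. Goodness gives $\mu(E_RE_B)\gtrsim a_n^2$. Tilt $\mu$ by $e^{-cE_B/a_n}$ with $c$ small. By Lemma 3, the mean of $E_R$ becomes at most $-c'a_n$.

The tilted measure is ferromagnetic, with unchanged couplings inside $\Lambda_{n/2}$. By Griffiths' inequality, its energy at $x\in\Lambda_R$ is at least that of the free box $x+\Lambda_{2AR}$. This box contains $\Lambda_{AR}$. Hence

$$\mu^{\rm free}_{AR}(\varepsilon_x)\le u-\Delta\quad(x\in\Lambda_R),\qquad \Delta\asymp a_n/n^3. \tag{15}$$

*Step 2: one cell.* Let $Q\subset Q'\subset Q''$ be concentric cubes of radii $s$, $As$ and $A(\epsilon)As$. Let $\pi$ be any mixture of critical zero-field measures in $Q''$, and let $\mu^+$ be the plus measure in $Q'$. Put $\Phi=S_Q/b_s$.

For $x\in Q$, let $m_x(\lambda)$ and $e_x(\lambda)$ be the means of $\sigma_x$ and $\varepsilon_x-u$ under $\pi$ tilted by $e^{\lambda\Phi}$. Define the nonnegative numbers

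$$p_x=\mu^+(\sigma_xe^{2\Phi}),\qquad q_x=\mu^+((\varepsilon_x-u)e^{2\Phi}).$$

By Lemmas 2 and 3, their averages over $Q$ are $O(\sqrt{g(s)})$ and $O(a_s/s^3)$.

Ginibre's inequality bounds the modulus of the mean of $\sigma_x\Phi^k$, under any boundary condition on $Q'$, by $\mu^+(\sigma_x\Phi^k)$. It also says that $(\varepsilon_x-\varepsilon_x')(\Phi^k\pm\Phi'^k)$ has nonnegative mean under $\mu^+\otimes\pi$. That is,

$$|\pi(\varepsilon_x\Phi^k)-\mu^+(\varepsilon_x)\pi(\Phi^k)|\le\mu^+(\varepsilon_x\Phi^k)-\pi(\varepsilon_x)\mu^+(\Phi^k).$$

The energy deficit relative to $\mu^+$ is a nonnegative function of the boundary spins of $Q'$. Lemma 2 therefore gives $u-\pi(\varepsilon_x)\le\mu^+(\varepsilon_x)-u$. With Griffiths' inequality we obtain

$$|\pi((\varepsilon_x-u)\Phi^k)|\le3\mu^+((\varepsilon_x-u)\Phi^k).$$

So the numerators of $m_x$ and $e_x$ are bounded by $p_x$ and $3q_x$ on the complex disc $|\lambda|\le2$. The numerator of $m_x$ differs there from its value under $\mu$ by at most $\epsilon p_x$. The denominator is bounded on the disc and is at least $1/2$ for real $\lambda$. Cauchy's estimates give, on $[-1,1]$,

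$$|m_x''|\lesssim p_x,\quad |e_x'|\lesssim q_x,\quad |m_x(0)|\le\epsilon p_x,\quad m_x'(0)\ge c\sqrt{g(s)}-C\epsilon p_x. \tag{16}$$

Call $x$ *typical* if $p_x$ and $q_x$ are at most eight times their averages. At least three quarters of the sites are typical. Now fix $\epsilon$ small. For typical $x$ and every $\pi$, the function $m_x$ then has slope $\gtrsim\sqrt{g(s)}$ on a fixed interval about $0$, and has a zero in that interval.

*Step 3: many cells.* Place $J$ cells in $\Lambda_R$ with disjoint cubes $Q''$ and $s\asymp nJ^{-1/3}$. Impose a boundary condition $\omega$ on $\Lambda_{AR}$, and a field $\lambda_i/b_s$ on cell $i$. Start with all $\lambda_i=-1$, and raise them to $1$ one after another. While $\lambda_i$ moves, Step 2 applies to cell $i$ and defines $m_x^\omega$ and $e_x^\omega$.

By Lemma 2, $\log\mu_{AR}^+(e^{\sigma(h)})-\log\mu_{AR}^-(e^{\sigma(h)})$ stays bounded along this path of fields $h$. Integrating its derivative gives

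$$\sum_i\sum_{x\in Q_i}\int_{-1}^1(m_x^+-m_x^-)\,d\lambda\lesssim b_s.$$

The integrands are nonnegative by FKG. So at least half of the sites in the cells are typical and have integral $O(\sqrt{g(s)}/J)$. For such a site, average over a centered interval of length $J^{-1/3}$ and use the bound on $m_x''$. This gives

$$m_x^+-m_x^-\lesssim J^{-2/3}\sqrt{g(s)}\qquad\text{on }[-\tfrac12,\tfrac12].$$

Let $\lambda^\omega$ be the zero of $m_x^\omega$. Since $m_x^-\le m_x^\omega\le m_x^+$, we get $|\lambda^\omega-\lambda^+|\lesssim J^{-2/3}$. By (c) and Eq. (15), $e_x^\omega(\lambda^\omega)\le-\Delta$. Eq. (10) gives $a_s/s^3\lesssim J^{1/2}\Delta$. So, for a fixed large $J$ and every $\omega$,

$$e_x^\omega(\lambda^+)\le-\Delta+CJ^{-1/6}\Delta\le-\Delta/2.$$

Averaging over $\omega$, we find a field with $|h|\le1_{\Lambda_n}/b_s$ and $\mu(\varepsilon_x;e^{\sigma(h)})\le-\Delta/2$. Put $Z=S_n/b_s$. Expanding the exponential and using Griffiths' inequality gives $\mu(\varepsilon_x;\cosh Z)\ge\Delta/2$. This holds for $\gtrsim n^3$ sites, so

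$$\mu(E_n;\cosh Z)\gtrsim a_n. \tag{17}$$

*Step 4: from $\cosh Z$ to $Z^2$.* Take an independent copy $\sigma'$ and condition on $\tau=\sigma\sigma'$, first in finite volume. The variables $\sigma^\pm=(\sigma\pm\sigma')/2$ then form two independent zero-field ferromagnets. Put $Z^\pm=(Z\pm Z')/2$. We have

$$\sigma_x\sigma_y-\sigma'_x\sigma'_y=2(\sigma_x^+\sigma_y^-+\sigma_x^-\sigma_y^+),\qquad \cosh Z-\cosh Z'=2\sinh Z^+\sinh Z^-.$$

In each ferromagnet, GHS gives $\langle\sigma_x^\pm\sinh Z^\pm\rangle\le\langle\sigma_x^\pm Z^\pm\rangle\langle\cosh Z^\pm\rangle$. Therefore $\mu(E_n;\cosh Z)\le\mathbb E[UV]$, where

$$U=\mathbb E[(E_n-E_n')Z^+Z^-\mid\tau]\ge0,\qquad V=\mathbb E[\cosh Z^+\cosh Z^-\mid\tau].$$

Here $\mathbb EU=\frac12\mu(E_n;Z^2)$, and $\mathbb E[UV^2]\lesssim a_n$ by Lemma 3, since $s\asymp n$. Cauchy–Schwarz and Eq. (17) give $\mathbb EU\gtrsim a_n$, which is Eq. (14). ∎

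### 2.4 $t\ne0$

- **Free energy**

*Proof of Theorem 1.* Choose $n$ with $|t|a_n$ comparable to a small constant. By Eq. (10), $n\asymp L_t$. Eq. (5, 13) give $F_s(t,0)\lesssim n^{-3}$.

The set function $\log\mu(e^{-tE_B})$ is superadditive for either sign of $t$. Indeed, its mixed difference on two disjoint sets is $t^2$ times an average of energy covariances in ferromagnets. With Lemma 3 and Taylor expansion,

$$F_s(t,0)\ge|\Lambda_n|^{-1}\log\mu(e^{-tE_n})\gtrsim n^{-3}.$$

The same argument with FKG gives $F_s(0,H)\asymp\ell_H^{-3}$.

Finally, $F_s$ is convex, and even in $H$. Thus

$$F_s(t,0)\le F_s(t,H)\le\tfrac12F_s(2t,0)+\tfrac12F_s(0,2H),$$

$$F_s(0,H/2)\le\tfrac12F_s(t,H)+\tfrac12F_s(-t,0)\lesssim F_s(t,H).$$

These prove Eq. (6). ∎

Convexity also gives $F_s(t,H)-F_s(t,0)\le HM\le F_s(t,2H)$. Put $H_t=C/b_{L_t}$ with $C$ large. Then, for small $H\ge H_t$,

$$M(t,H)\asymp H^{-1}\ell_H^{-3}\asymp\sqrt{g(\ell_H)}. \tag{18}$$

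Since $M$ is increasing and concave in $H>0$, we obtain for $t>0$

$$M(-t,0^+)^2\lesssim g(L_t),\qquad \chi(t)\gtrsim L_t^3g(L_t),\qquad \xi\log\xi\gtrsim L_t. \tag{19}$$

The last bound follows from the second and Eq. (9), because $g_t(j)\le e^{-j/\xi}$ implies $\chi(t)\le1+\chi_0(C\xi\log\xi)$. The remaining work is to reverse these three inequalities.

- **Below the block length**

**Lemma 5.** *For $n\le L_t$, we have $\langle E_n^2\rangle_t\lesssim a_n^2$, $\langle S_n^2\rangle_t\lesssim b_n^2$ and $g_t(n)\lesssim g(n)$. As $n/L_t\to0$, the total variation distance between $\langle\cdot\rangle_t$ and $\mu$ on $\Lambda_{n+1}$ tends to zero.*

*Proof.* The relative entropy per site of $\langle\cdot\rangle_t$ with respect to $\mu$ is $-t(\langle\varepsilon_0\rangle_t-u)-F_s(t,0)$. By convexity it is at most $F_s(2t,0)\lesssim L_t^{-3}$.

Let $f$ depend on $\Lambda_{n+1}$. Apply the entropy inequality to the sum of its translates on a grid of spacing $3A(\epsilon)n$. Lemma 2 gives

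$$\langle f\rangle_t\le\log\mu(e^f)+\epsilon+C_\epsilon(n/L_t)^3.$$

Pinsker's inequality proves the total variation statement. Taking $f=cX_n^2/v_n^2$ and using Lemma 3 proves the moment bounds. Finally, $n^6g_t(n)\lesssim\langle S_n^2\rangle_t$ by (a). ∎

Put $T(x,y)=\langle\varepsilon_0;\sigma_x\sigma_y\rangle_t\ge0$. Apply Eq. (11) to the edges at $0$, with

$$f=\delta_x/G_t(x)+\delta_y/G_t(y)-2\delta_z/G_t(z).$$

Since $(G_tf)_0=0$ and $T(x,x)=0$, we get

$$T(x,y)G_t(z)\le2T(x,z)G_t(y)+2T(y,z)G_t(x). \tag{20}$$

Such finite-volume inequalities pass to the limit through free boxes. We also need the plane sum $P_t(j)=\sum_{y\in[-j,j]^2}G_t(0,y)$.

**Lemma 6.** *There are $c_0,c_1>0$ with the following property. Let $n$ be large and good, let $|t|\le c_0/a_n$, and put $D_i=\{x\in\Lambda_{2n}:|x_i|>c_1n\}$. Then $P_t(2n)\asymp n^2g(n)$, and*

$$\sum_{x\in D_1}T(x,z)\gtrsim a_nG_t(z)\qquad\text{for every }z\in\mathbb Z^3. \tag{21}$$

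*Proof.* Write $\Omega=n^3g(n)$. Lemma 5 and the Gaussian moment bound make $E_nS_n^2/(a_nb_n^2)$ and its factors uniformly integrable. So for small $c_0$, Eq. (14) and $\langle S_n^2\rangle_t\asymp b_n^2$ hold at $t$. Hence

$$\chi_t(2n)\asymp\Omega,\qquad \sum_{x,y\in\Lambda_{2n}}T(x,y)\gtrsim a_n\Omega.$$

By (a), $\chi_t(2n)\lesssim nP_t(2n)$. The reverse bound follows from Lemma 5 and Eq. (9).

The terms with $|x|\le j=c_1n$ contribute at most

$$|\Lambda_j|^{-1}\langle E_j;S_{2j}S_{4n}\rangle_t\lesssim j^{-3}a_jb_jb_n\lesssim c_1^{3/4}a_n\Omega.$$

For small $c_1$ we may therefore restrict both $x$ and $y$ to $D_1\cup D_2\cup D_3$. Summing Eq. (20) gives Eq. (21) with this union in place of $D_1$.

Now sum over $z\in D_1\cap D_2\cap D_3$. On this set, $\sum G_t(z)\ge\chi_t(2n)-Cc_1nP_t(2n)\gtrsim\Omega$. Cubic symmetry gives $\sum_{x,y\in D_1}T(x,y)\gtrsim a_n\Omega$. A second use of Eq. (20) proves Eq. (21). ∎

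- **Above the block length**

**Lemma 7.** *There is $\rho>0$ such that, for any $t$ and $N$, either*

$$g_t(j)\le Ce^{-j/(8N)}\quad\text{for all }j, \tag{22}$$

*or, for all $1\le j\le k\le4N$,*

$$j^2g_t(j)\asymp P_t(j),\qquad P_t(k)\gtrsim(k/j)^\rho P_t(j). \tag{23}$$

*Proof.* The set $\Sigma=\{|z|=j\}$ separates $0$ from $2je_1$. On it, (a) gives $G_t1_\Sigma\asymp P_t(j)$. Lemma 1 with $h=Cg_t(j)1_\Sigma/P_t(j)$ yields

$$g_t(2j)\le C_1j^2g_t(j)^2/P_t(j).$$

So the numbers $y_i=4C_1(2^ij)^2g_t(2^ij)/P_t(j)$ satisfy $y_{i+1}\le y_i^2$. If $y_0\le1/e$ for some $j\le4N$, Eq. (22) follows.

Otherwise $j^2g_t(j)\gtrsim P_t(j)$ for all $j\le4N$, and the reverse bound follows from (a). For $j\le N$ we then have $P_t(2j)-P_t(j)\ge j^2g_t(4j)\gtrsim P_t(j)$. Iteration gives Eq. (23). ∎

The next lemma turns the effect of the energy on a nearby spin into an effect on two distant spins. It combines Lebowitz's duplication method [13] with the folding of [10]. A bar now denotes reflection in $\{x_1=0\}$.

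**Lemma 8.** *If $x_1,Y_1>0$, then $T(x,Y)\le T(x,\bar Y)$. Let $D\subset\{x_1>0\}$ be finite, and put $\Psi=\sum_{x\in D}\sigma_x\sigma'_x$ for two independent copies. For every $\lambda>0$,*

$$\sum_{x\in D}T(x,\bar Y)\,[G_t(Y-x)-G_t(\bar Y-x)]\le\lambda T(Y,\bar Y)+6\,\mathbb E\big[|\Psi|1_{|\Psi|>\lambda}\big]. \tag{24}$$

*Proof.* In a symmetric box, condition on $\mathcal U=\{x:x_1>0,\ \sigma_x=\sigma_{\bar x}\}$. The variables $(\sigma_x+\sigma_{\bar x})/2$ form a ferromagnet on $\mathcal U$ together with the plane. The variables $d_x=(\sigma_x-\sigma_{\bar x})/2$ form an independent ferromagnet on the rest of the half-box.

By Griffiths' inequality, both partition functions are log-supermodular in $\mathcal U$. So the law of $\mathcal U$ satisfies FKG. The conditional mean of $\varepsilon_0$ increases with $\mathcal U$, while that of $d_xd_Y$ decreases. Thus $\langle\varepsilon_0;d_xd_Y\rangle_t\le0$, which is the first claim.

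Next put $\tau=\sigma\sigma'$ and $W=(\varepsilon_0-\varepsilon_0')(\sigma_Y\sigma_{\bar Y}-\sigma'_Y\sigma'_{\bar Y})$. Given $\tau$, the law of $\sigma$ is ferromagnetic, and $\sigma_B-\sigma'_B=(1-\tau_B)\sigma_B$. Hence $\mathbb E[W\mid\tau]\ge0$. Direct expansion gives

$$\tfrac12\mathbb EW=T(Y,\bar Y),\qquad \tfrac12\mathbb E[W\tau_x\tau_Y]=T(x,\bar Y)G_t(Y-x)-T(x,Y)G_t(\bar Y-x).$$

By the first claim, the left side of Eq. (24) is at most $\frac12\mathbb E[W|\Psi|]$. Split at $|\Psi|=\lambda$ and use $|W|\le12$. ∎

**Proposition 9.** *Let $n$ be large and good, and put $N=4n\lceil\log n\rceil^{C_0}$ with $C_0$ a large integer. Then Eq. (22) holds for $t\ge c_0/a_n$, and*

$$M(t,0^+)^2\ge g(4N)/2\qquad\text{for }t\le-c_0/a_n. \tag{25}$$

*Proof.* Call $t$ *undecided* if $|t|\le c_0/a_n$, Eq. (23) holds, and $M(t,0^+)^2\le g_t(4N)/2$. We show that a finite-range susceptibility varies rapidly at every undecided $t$.

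*Step 1: choice of scale.* Put $I=\lceil2\log_2N\rceil$ and $\theta=1/(4I+4)$. Eq. (23) gives $g_t(4N)\gtrsim N^{-2}$. By (b), $g_t(j)<\frac34g_t(4N)$ for $j\ge N^3$. So there is a first $R=2^iN$, with $0\le i\le I$, such that

$$g_t(8R)\le(1-\theta)g_t(4R).$$

Minimality and Eq. (23) give $g_t(j)\asymp g_t(N)$ for $R/4\le j\le4R$. In particular,

$$R^2g_t(R)\gtrsim(N/n)^\rho P_t(2n). \tag{26}$$

*Step 2: a gradient bound.* By convexity, $g_t(k)-g_t(k+1)\gtrsim\theta g_t(R)/R$ for $R\le k\le4R$. For $w(k)=g_t(k)-G_t(k,y)$, facts (a) and (b) give

$$w(k)-w(k+1)\le\frac{2w(R/2)}R\le\frac{8\|y\|_1g_t(R/4)}{R^2}.$$

So $G_t(k,y)-G_t(k+1,y)\gtrsim\theta g_t(R)/R$ whenever $\|y\|_1\le2c\theta R$, with $c$ small.

Let $\mathcal Y$ be the set of $Y$ with $2R\le Y_1\le3R$ and $|Y_2|+|Y_3|\le c\theta R$. Let $D=D_1\cap\{x_1>0\}$. Since $n\ll\theta R$,

$$G_t(Y-x)-G_t(\bar Y-x)\gtrsim\theta ng_t(R)/R\qquad(x\in D,\ Y\in\mathcal Y). \tag{27}$$

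*Step 3: distant spins.* The Gaussian moment bound, Lemma 5 and Eq. (8) give

$$\mathbb E\Psi^{2k}\le((2k-1)!!)^2\Big(\sum_{x,y\in D}G_t(x-y)^2\Big)^k\le(Ck\,n^3g(n))^{2k}.$$

With $\lambda=C'n^3g(n)\log n$, the last term of Eq. (24) is at most $n^{-100}$.

By Eq. (21) and the first claim of Lemma 8, $\sum_{x\in D}T(x,\bar Y)\gtrsim a_nG_t(Y)$. With Eq. (27), the left side of Eq. (24) exceeds $n^{-20}$, so the error term is negligible. Hence

$$\frac{T(Y,\bar Y)}{G_t(Y)}\gtrsim\frac{a_n\,g_t(R)}{R\,P_t(2n)\log^2n}.$$

Apply Eq. (20) to $(Y,\bar Y,z)$. Sum over $z\in\Lambda_R$ and over the $\asymp\theta^2R^3$ points of $\mathcal Y$. By Eq. (26),

$$\sum_{|x-z|\le4R}T(x,z)\gtrsim\chi_t(R)\,a_n(N/n)^\rho/\log^4n.$$

By translation invariance and Fatou's lemma, the left side is at most $-\partial_t\chi_t(4R)$ for almost every $t$. Also $\chi_t(4R)\lesssim\chi_t(R)$ by (a). Therefore, at almost every undecided $t$,

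$$-\partial_t\sum_{i=0}^I\log\chi_t(2^{i+2}N)\gtrsim a_n(\log n)^{C_0\rho-4}. \tag{28}$$

*Step 4: integration.* The sum in Eq. (28) is monotone in $t$ and lies between $0$ and $C\log^2n$. If $C_0\rho>6$, each of $(0,c_0/a_n)$ and $(-c_0/a_n,0)$ must contain a value that is not undecided.

At the positive value $M(t,0^+)=0$, so Eq. (22) holds. At the negative value $g_t\ge g$ excludes Eq. (22), so $M(t,0^+)^2>g(4N)/2$. Griffiths' inequality extends both conclusions to larger $|t|$. ∎

- **Scaling laws and critical exponents**

*Proof of Theorem 2.* Put $\nu=(2-\alpha)/3$. Theorem 1 gives

$$L_t=|t|^{-\nu+o(1)},\qquad a_n=n^{1/\nu+o(1)},\qquad \mathcal C(n)=n^{\alpha/\nu+o(1)}.$$

Choose $\kappa>0$ with $1+\kappa<2^{\alpha/\nu}$. For fixed $\epsilon>0$ and small $t>0$, the interval $[L_t^{1+\epsilon},L_t^{1+2\epsilon}]$ contains a good $n$, since otherwise $\mathcal C$ would grow too slowly across it.

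For this $n$ we have $t\ge c_0/a_n$, so Proposition 9 applies. It gives $\xi(t)\le8N$, $\chi(t)\le1+\chi_0(CN\log N)$ and $M(-t,0^+)^2\ge g(4N)/2$. Let $\epsilon\downarrow0$ and use Eq. (9, 19). We obtain

$$\xi(t)=L_t^{1+o(1)},\qquad \chi(t)=L_t^{3+o(1)}g(L_t),\qquad M(-t,0^+)^2=L_t^{o(1)}g(L_t). \tag{29}$$

This proves Eq. (7).

By Eq. (29), and Eq. (18) at $t=0$, the existence of any one of $\beta,\gamma,\delta$ is equivalent to $g(n)=n^{-1-\eta+o(1)}$ for some $\eta$. In that case

$$\beta=\frac{\nu(1+\eta)}2,\qquad \gamma=\nu(2-\eta),\qquad \delta=\frac{5-\eta}{1+\eta}. \tag{30}$$

The last relation is the one found in [7]. Together with $3\nu=2-\alpha$, Eq. (30) gives Eq. (1-2). ∎

## 3. Discussion and conclusions

### 3.1 About Eq. (6)

Suppose that $\alpha>0$ and $\eta$ exist, and let $\approx$ mean that the ratio of logarithms tends to one. Then Eq. (6) reads

$$F_s\approx|t|^{2-\alpha}+|H|^{1+1/\delta}.$$

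Eq. (18) gives the equation of state for $H\ge H_t$. Monotonicity, concavity and Eq. (29) extend it to smaller fields:

$$H\approx t^\gamma M+M^\delta\quad(t>0),\qquad M\approx|t|^\beta+H^{1/\delta}\quad(t<0). \tag{31}$$

So above the critical temperature, the $M$-dependent part of the free energy has the form $t^\gamma M^2+M^{\delta+1}$. The term $D_2M^x$ of [1] is confirmed, with $x=\delta+1$. The term linear in $M$ must be replaced by a quadratic one.

Taking $\alpha=0.110$ and $\delta=4.80$ as inputs, our relations give $\nu=0.630$, $\beta=0.326$ and $\gamma=1.238$, in agreement with Eq. (3).

### 3.2 Correlation length $\xi$

For $\alpha>0$ and $t>0$, Eq. (6, 29) give $F_s(t,0)=\xi^{-3+o(1)}$. This is the relation assumed in [1], and it does not require $\eta$ to exist.

If $\alpha=0$ in our convention, Eq. (19) gives $3\nu\ge2$ and $2\beta+\gamma\ge2$. So whenever these exponents exist, with no assumption of positivity,

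$$\alpha=\max(0,\,2-3\nu)=\max(0,\,2-2\beta-\gamma). \tag{32}$$

### 3.3 Correlation function $G(r)$

In [1], Fisher's law is obtained by cutting off the integral of the critical correlation function at $\xi$. For $\alpha>0$, Eq. (9, 29) justify that step:

$$\chi(t)=\xi^{o(1)}\sum_{|x|\le\xi}G_0(x). \tag{33}$$

### 3.4 What has been proved

Starting from the critical estimates in Eq. (8), we determined the singular free energy of the three-dimensional Ising model up to constants, with no assumption on exponents. This gives $\alpha=\alpha'$. When the exponents exist and $\alpha>0$, we proved the laws of Rushbrooke, Widom, Josephson and Fisher.

We have not constructed an exact scaling function, and we have not treated the low-temperature exponents $\gamma'$ and $\nu'$.

## References

[1] J. Tian and Y. Gui, *An assumption about the free energy near the critical point*, arXiv preprint (2003).

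[2] B. Widom, J. Chem. Phys. 43, 3898 (1965).

[3] L. P. Kadanoff, Physics 2, 263 (1966).

[4] G. S. Rushbrooke, J. Chem. Phys. 39, 842 (1963); R. B. Griffiths, J. Chem. Phys. 43, 1958 (1965); B. D. Josephson, Proc. Phys. Soc. 92, 269 and 276 (1967); M. E. Fisher, Phys. Rev. 180, 594 (1969); A. D. Sokal, J. Stat. Phys. 25, 51 (1981).

[5] H. Kesten, Commun. Math. Phys. 109, 109 (1987); H. Duminil-Copin and I. Manolescu, *Planar random-cluster model: scaling relations*, Forum Math. Pi 10 (2022).

[6] M. Aizenman and R. Fernández, J. Stat. Phys. 44, 393 (1986); R. Panis, arXiv:2608.24868.

[7] X. Li, W. Mei and A. Xia, *Scaling relations for the three-dimensional Ising model*, arXiv:2612.27027.

[8] Huang, Theorem 5.1 of the work cited as [Hua2] in [7]. We use it in the form (UB) stated there.

[9] M. Aizenman, H. Duminil-Copin and V. Sidoravicius, Commun. Math. Phys. 334, 719 (2015).

[10] A. Messager and S. Miracle-Solé, J. Stat. Phys. 17, 245 (1977).

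[11] J. Fröhlich, B. Simon and T. Spencer, Commun. Math. Phys. 50, 79 (1976); M. Aizenman and H. Duminil-Copin, Ann. Math. 194, 163 (2021), Section 5.

[12] J. Ding, J. Song and R. Sun, *A new correlation inequality for Ising models with external fields*, Probab. Theory Relat. Fields 186, 477 (2023).

[13] J. L. Lebowitz, J. Stat. Phys. 16, 463 (1977).
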